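\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Cutoff profile of the adjacent walk on the simplex}
\author{Claude}
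\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the adjacent walk on the $N$-simplex with symmetric Beta resampling of
arbitrary parameter $\alpha>0$. For every initial condition and every time
$t\gg N^2$, we show that the total variation distance to equilibrium is, up to
$o(1)$, an explicit function of the solution of a discrete heat equation. This
proves cutoff for all $\alpha>0$, as conjectured by Caputo, Labb\'e and Lacoin,
with a window of order $N^2$ and a Gaussian profile. The separation distance is
shown to have a Gumbel profile. The worst-case Gaussian profile is extended to
the same dynamics on a large class of weighted graphs, which contains the tori
of any fixed dimension and the hypercube.

\medskip\noindent
{\bf MSC 2020 subject classifications}: Primary 60J25; Secondary 37A25, 82C22.\\
{\bf Keywords}: {\it Mixing time; Cutoff profile; Adjacent walk; KMP model.}
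\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The adjacent walk moves $N-1$ ordered points of an interval by repeatedly
redrawing one of them between its two neighbours. It is among the simplest
Gibbs samplers with a continuous state space, and its spacings evolve as the
closed Kipnis--Marchioro--Presutti (KMP) chain \cite{KMP}.

Randall and Winkler \cite{RW} found the order $N^2\log N$ of its mixing time.
Caputo, Labb\'e and Lacoin \cite{CLL} proved cutoff at time
$\pi^{-2}N^2\log N$ when the new position is drawn from a
$\mathrm{Beta}(\alpha,\alpha)$ law with $\alpha\ge1$. They conjectured that the
restriction on $\alpha$ is unnecessary \cite[Remark 3]{CLL}, and their lower
bound suggested a window of order $N^2$. To our knowledge both questions have
remained open.

Here we settle both by computing the distance to equilibrium up to $o(1)$, for
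every $\alpha>0$, every initial condition and every time $t\gg N^2$. We also
obtain the profile of the separation distance and an extension to general
graphs.

\subsection{Model and results}
Fix $\alpha>0$. We describe points $0=X_0\le X_1\le\dots\le X_N=N$ by their
normalized spacings $\eta(k)=(X_k-X_{k-1})/N$. The state space is
\[
\Omega_N:=\Big\{\eta\in[0,\infty)^\Lambda:\ \sum_{y\in\Lambda}\eta(y)=1\Big\},
\qquad \Lambda=\{1,\dots,N\}.
\]
Each edge $\{y,z\}=\{k,k+1\}$ rings at rate $1$ and then performs the update
\begin{equation}\label{update}
(\eta(y),\eta(z))\longmapsto(\eta(y)+\eta(z))\,(U,1-U),
\end{equation}
with an independent $U\sim\mathrm{Beta}(\alpha,\alpha)$. The case $\alpha=1$ is
uniform resampling. The process $(\eta_t)$ is reversible with respect to the
Dirichlet law $\pi_N$ with all parameters equal to $\alpha$. Let $P_t^\xi$ be
the law of $\eta_t$ when $\eta_0=\xi$, and set
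\[
d_N(t):=\sup_{\xi\in\Omega_N}\|P^\xi_t-\pi_N\|_{TV},\qquad
T_N(\eps):=\inf\{t\ge 0:d_N(t)<\eps\}.
\]

Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Euclidean product and
norm of $\R^\Lambda$. The centred mean profile $u^\xi_t:=N\,\E[\eta_t]-1$ solves
the discrete heat equation:
\begin{equation}\label{heat}
u^\xi_t=N\sum_{j=1}^{N-1}e^{-\lambda_jt}\langle\xi,\phi_j\rangle\phi_j,
\end{equation}
where
\[
\lambda_j=1-\cos\frac{j\pi}N,\qquad
\phi_j(k)=\sqrt{\frac2N}\cos\frac{j\pi(k-\frac12)}N .
\]
We put $\lambda:=\lambda_1$ and
\[
F(r):=\erf\big(r\sqrt{\alpha/8}\big),\qquad
\erf(r):=\frac2{\sqrt\pi}\int_0^re^{-z^2}\dd z .
\]
Our main theorem reads as follows.

\begin{theorem}\label{Th:main}
For any $\alpha>0$ and any sequence $t_N$ such that $t_N/N^2\to\infty$,
\[
\lim_{N\to\infty}\ \sup_{\xi\in\Omega_N}
\Big|\,\|P^\xi_{t_N}-\pi_N\|_{TV}-F\big(\|u^\xi_{t_N}\|\big)\Big|=0 .
\]
\end{theorem}

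The range of times is optimal: for the flat initial condition the formula fails
at $t_N=cN^2$ for every $c>0$, see Remark \ref{Rem:range}. Maximizing over $\xi$
gives the worst-case profile.

\begin{corollary}\label{Cor:profile}
For any $\alpha>0$ and $s\in\R$,
\[
\lim_{N\to\infty}d_N\Big(\frac{\frac12\log N+s}{\lambda}\Big)
=\erf\Big(\frac{\sqrt\alpha}{2}\,e^{-s}\Big).
\]
Consequently, for every $\eps\in(0,1)$,
\[
T_N(\eps)=\frac{N^2}{\pi^2}
\Big(\log N+\log\alpha-2\log\big(2\erf^{-1}(\eps)\big)+o(1)\Big).
\]
\end{corollary}

Theorem \ref{Th:main} also describes initial conditions that mix earlier. For
instance, if $N$ is odd and $\xi$ is concentrated on the middle site, then
$\langle\xi,\phi_1\rangle=0$ and there is a cutoff at time
$(2\lambda_2)^{-1}\log N\sim(4\pi^2)^{-1}N^2\log N$.

\subsection{Profile for the separation distance}
Following \cite{CLL}, define
\[
d^{\,\sep}_N(t):=1-\inf_{A,B}
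\frac{\int_AP^\xi_t(B)\,\pi_N(\mathrm d\xi)}{\pi_N(A)\pi_N(B)},
\qquad
d'_N(t):=1-\inf_{\xi,B}\frac{P^\xi_t(B)}{\pi_N(B)},
\]
where $A,B$ range over Borel sets of positive measure. For $\alpha\ge1$, cutoff
at time $2\pi^{-2}N^2\log N$ is proved in \cite{CLL}. The equality of the two
distances is conjectured in \cite[Remark 5]{CLL}.

\begin{theorem}\label{Th:sep}
For any $\alpha>0$ one has $d^{\,\sep}_N=d'_N$, and for every $s\in\R$,
\[
\lim_{N\to\infty}d^{\,\sep}_N\Big(\frac{\log N+s}{\lambda}\Big)
=1-\exp\big(-2\alpha e^{-s}\big).
\]
\end{theorem}

\subsection{Generalization to weighted graphs}\label{sec:graphs}
Let now $\Lambda$ be the vertex set of a connected graph with $N$ vertices, in
which the edge $e=\{y,z\}$ performs the update \eqref{update} at rate
$c_e=c_{yz}>0$. The law $\pi_N$ is still reversible, and $d_N$, $T_N$ are defined
as before. Let $p_t=e^{t\cG}$ be the kernel of the random walk with generator
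\[
\cG f(y)=\frac12\sum_z c_{yz}\big(f(z)-f(y)\big).
\]
Let $0<\lambda=\lambda_1\le\dots\le\lambda_{N-1}$ be the nonzero eigenvalues of
$-\cG$, with orthonormal eigenvectors $\phi_j$. On the segment this agrees with
the notation above. Set
\[
\psi(t):=\max_{x}p_{2t}(x,x)-\frac1N,\qquad
\beta_N:=\max_xp_{1/\lambda}(x,x).
\]

\begin{theorem}\label{Th:graphs}
Consider a sequence of connected weighted graphs such that $N\to\infty$ and
\begin{equation}\label{hyp}
\beta_N\log N\to0 .
\end{equation}
Then, for any $\alpha>0$,
\[
\sup_{t\ge0}\Big|d_N(t)-F\big(N\sqrt{\psi(t)}\big)\Big|\to0 .
\]
In particular there is cutoff: $T_N(\eps)=t_*+O(1/\lambda)$, where $t_*$ solves
$\psi(t_*)=N^{-2}$ and satisfies $\frac12\log N\le\lambda t_*\le\log N$.
\end{theorem}

Condition \eqref{hyp} holds on every sequence of graphs with unit rates whose
relaxation time satisfies $1/\lambda\gg(\log N)^2$, see Lemma \ref{Lem:return}.
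On the torus $(\mathbb Z/n\mathbb Z)^d$ with $d$ fixed, one finds the profile
$\erf(\sqrt{\alpha d}\,e^{-s}/2)$ at time $(\frac12\log N+s)/\lambda$. The
condition also holds on the hypercube $\{0,1\}^d$, where $\lambda=1$ and
$\beta_N=(\frac{1+e^{-1}}2)^d$. There the profile is $F(e^{-s})$ at time
$\frac12\log(dN)+s$.

\begin{remark}
Some assumption is needed in Theorem \ref{Th:graphs}. Take $\alpha=1$ and the
complete graph with rates $2/N$. Then $\psi(t)\le e^{-2t}$, so the formula
predicts equilibrium at $t=\frac32\log N$. Start with all the mass at one tagged
vertex. Whenever the tagged vertex is updated, move the tag to the endpoint
receiving the larger share. By time $t$ the tag undergoes $(3+o(1))\log N$
updates, and each multiplies its mass by at least $\max(U,1-U)$. Since
$-3\,\E\log\max(U,1-U)=3(1-\log2)<0.93$, that mass exceeds $N^{-0.93}$ with high
probability. Under $\pi_N$ the largest coordinate is of order $N^{-1}\log N$, so
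$d_N(t)\to1$.
\end{remark}

\subsection{Comments on the proof and related work}
The upper bound of \cite{CLL} combines a coupling with censoring and the FKG
inequality, and log-concavity is the source of the restriction $\alpha\ge1$. The
same authors treated gradient interfaces with convex potential in \cite{CLL2}.
Our argument uses none of these tools.

We start from the hidden temperature representation of De Masi, Ferrari and
Gabrielli \cite{DFG}, extended to all $\alpha$ by Giardin\`a, Redig and van Tol
\cite{GRT}. It says that mixtures of product Gamma laws are preserved, with
scale parameters evolving by random averaging. Lemma \ref{Lem:hidden} is its
matrix form. The hidden model was used for spectral questions in
\cite{KQS,CQS}. In particular, by \cite{CQS} the spectral gap of the adjacent
walk equals $\lambda$ for all $\alpha>0$; we do not use this fact.

A deterministic initial condition is not a mixture of product Gamma laws. Our
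main observation is that, given the hidden process, $\eta_t$ is nevertheless the
image of a sample of $\pi_N$ under an explicit map. In logarithmic coordinates
this map is the gradient of a convex function, and we compute the density of
$\eta_t$ by a change of variables. The map involves denominators which behave
like Gamma variables and lack negative moments when $\alpha$ is small. We handle
them by size-biasing. The outcome is Proposition \ref{Prop:criterion}, which
reduces the problem on any graph to one second moment estimate.

That estimate is proved in Section \ref{sec:segment} for the segment and in
Section \ref{sec:general} for general graphs. The use of Nash's argument and of
a martingale decomposition around the heat flow follows the work of Quattropani
and Sau \cite{QS} and of Sau \cite{Sau} on the averaging process.

The idea of obtaining a Gaussian profile by comparison with an exponential tilt
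of equilibrium comes from Lacoin's work on the exclusion process on the circle
\cite{Lac}. For exclusion, Chen \cite{Chen} recently obtained the profile on
higher-dimensional tori. Hermon, Kozma and Salez \cite{HKS} proved cutoff for
exclusion on general graphs under the assumption that
$N\max_xp_{u/\lambda}(x,x)$ is bounded for each $u>0$. These works rely on tools
specific to exclusion. For KMP dynamics on other graphs, total variation upper
bounds up to constant factors can be found in \cite{Kac}.

\section{Preliminaries}

In this section and the next one the weighted graph is arbitrary.

\subsection{Notation}
Products and quotients of vectors are taken coordinatewise, and $(\e_x)$ is the
canonical basis of $\R^\Lambda$. We write $\bar f=N^{-1}\sum_yf(y)$ and
$\Pi f=f-\bar f$. Edges are oriented arbitrarily, and $\nabla_ef=f(z)-f(y)$ for
$e=(y,z)$. We have
\[
\psi(t)=\max_x\|\Pi p_t\e_x\|^2=\max_x\sum_{j\ge1}e^{-2\lambda_jt}\phi_j(x)^2,
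\]
and by convexity $\|\Pi p_tf\|^2\le\psi(t)$ for every probability vector $f$.
The Dirichlet law satisfies
\begin{equation}\label{dirichlet}
\var_{\pi_N}\langle f,\eta\rangle\le\frac{\|f\|^2}{\alpha N^2},\qquad
\pi_N\big(\eta(y)^2\big)\le\frac{1+\alpha^{-1}}{N^2}.
\end{equation}

The letter $C$ denotes constants depending only on $\alpha$, and
\[
\kappa:=\frac{\alpha}{2\alpha+1}.
\]
The symbols $o_P$, $O_P$ refer to bounds in probability as $N\to\infty$; for
vectors they refer to $\|\cdot\|$. For finite measures, $\|\mu-\nu\|_{TV}$ is
half the mass of $|\mu-\nu|$. Finally, $\cZ$ is a standard Gaussian variable.

\subsection{Graphical construction and hidden parameters}
For $e=(y,z)$ and $u\in[0,1]$, let $M(e,u)$ be the identity matrix with rows $y$
and $z$ both replaced by $u\e_y+(1-u)\e_z$. On row vectors it performs the update
\eqref{update}. On a column vector $f$ it replaces both $f(y)$ and $f(z)$ by
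$uf(y)+(1-u)f(z)$.

Let $e_i=(y_i,z_i)$ be the successive edges that ring, and $U_i$ the associated
Beta variables. If $n$ rings occur in $[0,t]$, then
\[
\eta_t=\xi K_t,\qquad K_t:=M(e_1,U_1)\cdots M(e_n,U_n).
\]
Independently of the clocks and of the $U_i$, let $\gamma_0$ have i.i.d.\ Gamma
coordinates of shape $\alpha$ and mean $1$, and set $\gamma_t:=\gamma_0K_t$. Let
$\hat U_i$ be the value of $\gamma(y_i)/(\gamma(y_i)+\gamma(z_i))$ just before
the $i$-th ring, and define
\[
H_t:=M(e_n,\hat U_n)\cdots M(e_1,\hat U_1),\qquad h^x_t:=H_t\e_x .
\]

\begin{lemma}[cf.\ \cite{DFG,GRT}]\label{Lem:hidden}
The $\hat U_i$ are i.i.d.\ $\mathrm{Beta}(\alpha,\alpha)$ and independent of the
clocks. For each $t$, the vector $\gamma_t$ has the law of $\gamma_0$ and is
independent of $(H_s)_{s\le t}$. Moreover,
\begin{equation}\label{duality}
\gamma_0(x)K_t(x,y)=\gamma_t(y)H_t(y,x),\qquad x,y\in\Lambda .
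\end{equation}
\end{lemma}

\begin{proof}
Condition on the clocks, and let $\gamma_\pm$ be the vectors after and before the
$i$-th ring. Suppose that $\gamma_-$ has the law of $\gamma_0$ and is independent
of $\hat U_1,\dots,\hat U_{i-1}$. By the Beta--Gamma algebra, $\hat U_i$ is a
Beta variable independent of $\gamma_-(y_i)+\gamma_-(z_i)$ and of the other
coordinates. The map $(\gamma_-,U_i)\mapsto(\gamma_+,\hat U_i)$ exchanges the
roles of $U_i$ and $\hat U_i$, so it preserves the law. The distributional claims
follow by induction.

Next we have
\[
\diag(\gamma_-)M(e_i,U_i)=M(e_i,\hat U_i)^{\top}\diag(\gamma_+).
\]
Indeed, for $a,b\in e_i$ the $(a,b)$ entry of both sides is
$\gamma_-(a)\gamma_+(b)/(\gamma_-(y_i)+\gamma_-(z_i))$, and the other entries
clearly agree. Iterating gives \eqref{duality}.
\end{proof}

Summing \eqref{duality} over $y$ gives
$\gamma_0(x)=\langle\gamma_t,h^x_t\rangle$. For a given $t$, set
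\[
\Sigma:=\sum_y\gamma_t(y),\qquad g:=\frac{\gamma_t}{\Sigma},\qquad
S_x:=\frac{h^x_t}{\overline{h^x_t}}.
\]
Then $g$ has law $\pi_N$ and is independent of $H_t$, and \eqref{duality} yields
\begin{equation}\label{repr}
\eta_t=g\sum_x\xi(x)\frac{S_x}{\langle g,S_x\rangle}.
\end{equation}

\subsection{Second moments}
Fix $x$, write $h_s=h^x_s\ge0$ and $m_s=\sum_yh_s(y)$, and define
\[
V(s):=\E\|\Pi h_s\|^2,\qquad
D(s):=\sum_ec_e\E(\nabla_eh_s)^2=2\sum_j\lambda_j\E\langle h_s,\phi_j\rangle^2 .
\]
For $\omega\in\R^\Lambda$, let $D_\omega(s)$ be defined like $D(s)$, with the term
$e=(y,z)$ multiplied by $\frac12(\omega(y)+\omega(z))$.

\begin{lemma}\label{Lem:moments}
\begin{enumerate}[(a)]
\item For deterministic weights $\omega_s\in\R^\Lambda$, smooth in $s$,
\[
\partial_s\E\langle\omega_s,h_s^2\rangle
=-\kappa D_{\omega_s}(s)+\E\big\langle(\partial_s+\cG)\omega_s,h_s^2\big\rangle .
\]
\item We have $\partial_s\E\|h_s\|^2=-\kappa D(s)$, $\E m_s^2\le1+\alpha^{-1}$,
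and $V'\le-\kappa D\le-2\kappa\lambda V$.
\item Let $y\mapsto q_s(y)$ be a deterministic vector-valued solution of
$(\partial_s+\cG)q_s=0$, and put $\omega_s(y)=\|q_s(y)\|^2$. Then
$Y_s=\sum_yh_s(y)q_s(y)$ is a martingale, and for $r\le u$,
\[
\E\|Y_u-Y_r\|^2\le\int_r^uD_{\omega_s}(s)\dd s .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $\E\hat U=\frac12$ and $\var\hat U=\frac1{4(2\alpha+1)}$. At a ring
of $e=(y,z)$, the mean variation of $\langle\omega,h^2\rangle$ is therefore
\[
-\kappa\,\frac{\omega(y)+\omega(z)}2(\nabla_eh)^2
-\frac12\nabla_e\omega\,\nabla_e(h^2).
\]
Summation by parts gives (a), and the choice $\omega=1$ gives the first claim of
(b). In particular $\int_0^\infty D\le1/\kappa$.

The jump of $h$ is $\nabla_eh\,[(1-\hat U)\e_y-\hat U\e_z]$. Hence $m$ is a
martingale with $\partial_s\E m_s^2=D(s)/(2\alpha+1)$. Since
$V=\E\|h\|^2-\E m^2/N$ and $D\ge2\lambda V$, the rest of (b) follows.

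The drift of $h$ is $\cG h$, so $Y$ is a martingale. Its jump is
$\nabla_eh\,[(1-\hat U)q(y)-\hat Uq(z)]$. By convexity the mean square of this
jump is at most $\frac12(\omega(y)+\omega(z))(\nabla_eh)^2$, which gives (c).
\end{proof}

\subsection{Exponential tilts}
We call a sequence of vectors $w=w_N$ \emph{admissible} if $\bar w=0$,
$\|w\|=O(1)$ and $\|w\|_\infty\to0$. We set
\[
\rho_w(\eta):=\exp\Big(\alpha N\langle w,\eta\rangle-\frac\alpha2\|w\|^2\Big).
\]

\begin{lemma}\label{Lem:tilt}
Let $w,w'$ be admissible.
\begin{enumerate}[(a)]
\item If $\|w\|\to r$, then under $\pi_N$ the variable
$\alpha N\langle w,\eta\rangle$ converges in law to $\sqrt\alpha\,r\cZ$.
\item $\pi_N(\rho_w)\to1$ and $\|\rho_w\pi_N-\pi_N\|_{TV}=F(\|w\|)+o(1)$.
\item If $\|w-w'\|\to0$, then $\pi_N(|\rho_w-\rho_{w'}|)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize $\eta=\gamma_0/\Sigma$, where $\Sigma=\sum_y\gamma_0(y)$ is independent of
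$\eta$ and has mean $N$. For fixed $z\in\R$,
\[
\E e^{z\alpha\langle w,\gamma_0\rangle}=\prod_y(1-zw(y))^{-\alpha}
=\exp\Big(\frac{\alpha z^2}2\|w\|^2+o(1)\Big).
\]
Since $\Sigma/N\to1$ in probability, (a) follows. By Jensen's inequality,
$\pi_N(e^{2\alpha N\langle w,\eta\rangle})\le\E e^{2\alpha\langle w,\gamma_0\rangle}$,
so $\rho_w$ is bounded in $L^2(\pi_N)$. Now (b) follows from (a), along
subsequences, and from the identity
$\frac12\E|e^{b\cZ-b^2/2}-1|=\erf(|b|/\sqrt8)$. For (c), \eqref{dirichlet} shows
that $\rho_w/\rho_{w'}\to1$ in probability, and we use the $L^2$ bound again.
\end{proof}

\section{Comparison with a tilted measure}\label{sec:criterion}

\subsection{Decomposition of the proof}
We consider a sequence of graphs with $N\to\infty$, of times $t$, and of initial
conditions $\xi$.

\begin{proposition}\label{Prop:criterion}
Let $(v_x)_{x\in\Lambda}$ be random vectors with $\bar v_x=0$, which are functions
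of the clocks and of the $U_i$ only, and put $v=\sum_x\xi(x)v_x$. Assume that for
some deterministic $C_0<\infty$ and $\eps_N\to0$, almost surely
\begin{equation}\label{H1}
\max_x\|v_x\|\le\eps_N\sqrt N,\qquad\|v\|\le C_0,\qquad\|v\|_\infty\le\eps_N .
\end{equation}
Assume also that
\begin{equation}\label{H2}
\max_x\E\big\|N\Pi h^x_t-\gamma_0(x)v_x\big\|^2\to0 .
\end{equation}
Then the following hold.
\begin{enumerate}[(a)]
\item $\|P^\xi_t-\pi_N\|_{TV}\le\E F(\|v\|)+o(1)$.
\item If moreover $v-\E v=o_P(1)$, then $\|P^\xi_t-\rho_{\E v}\,\pi_N\|_{TV}\to0$.
In particular $\|P^\xi_t-\pi_N\|_{TV}=F(\|\E v\|)+o(1)$.
\end{enumerate}
\end{proposition}

The proof rests on two lemmas. The first analyses the map \eqref{repr} when the
hidden process is frozen.

\begin{lemma}\label{Lem:jacobian}
Let $(S_x)_{x\in\Lambda}$ be deterministic nonnegative vectors with $\bar S_x=1$
and $\sigma:=\max_x\|S_x-1\|=o(\sqrt N)$. Let $g$ have law $\pi_N$, and set
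\[
w:=\sum_x\xi(x)S_x-1,\qquad
\theta:=\sum_x\xi(x)\frac{S_x}{\langle g,S_x\rangle},\qquad
\Psi(g):=\theta g .
\]
\begin{enumerate}[(a)]
\item We have $\theta=1+w+o_P(1)$.
\item If $w$ is admissible, then
$\|\mathrm{Law}(\Psi(g))-\rho_w\pi_N\|_{TV}\to0$.
\end{enumerate}
\end{lemma}

The second lemma allows us to divide by $\gamma_0(x)$ in \eqref{H2}. Define
\[
R_x:=\frac{Nh^x_t}{\gamma_0(x)}=\frac{NK_t(x,\cdot)}{\gamma_t}.
\]
Then $S_x-1=\Pi R_x/\bar R_x$, and
\begin{equation}\label{normal}
N=\langle\gamma_t,R_x\rangle=\Sigma\bar R_x+\langle\gamma_t,\Pi R_x\rangle .
\end{equation}

\begin{lemma}\label{Lem:bias}
Under \eqref{H1} and \eqref{H2}, there is an event $G$ with $\P(G)\to1$ such that
\[
\max_x\E\big[\ind_G\|\Pi R_x-v_x\|^2\big]\to0 .
\]
Moreover $\max_x\|S_x-1\|=o_P(\sqrt N)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Prop:criterion}]
Lemmas \ref{Lem:tilt} and \ref{Lem:jacobian} hold for arbitrary deterministic
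sequences, so their conclusions are uniform once the rates in their hypotheses
are fixed. We may thus apply them conditionally on $H_t$, whenever their
hypotheses hold in probability.

By \eqref{repr} we have $\eta_t=\theta g$, and by the definition of $R_x$,
\[
\theta=\frac\Sigma N\sum_x\xi(x)R_x .
\]
Lemma \ref{Lem:bias} and the bound $\|v\|\le C_0$ give $\Pi\theta=v+o_P(1)$. On
the other hand, Lemma \ref{Lem:jacobian}(a) gives $\Pi\theta=w+o_P(1)$, where $w$
is a function of $H_t$. Hence $w=v+o_P(1)$, so $\|w\|\le C_0+o_P(1)$ and
$\|w\|_\infty=o_P(1)$. Lemma \ref{Lem:jacobian}(b) then yields
\[
\|\mathrm{Law}(\eta_t\mid H_t)-\rho_w\pi_N\|_{TV}=o_P(1).
\]
By Lemma \ref{Lem:tilt}(b), the distance from $\mathrm{Law}(\eta_t\mid H_t)$ to
$\pi_N$ is $F(\|v\|)+o_P(1)$. Averaging over $H_t$ proves (a). In case (b), Lemma
\ref{Lem:tilt}(c) allows us to replace $\rho_w$ by the deterministic function
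$\rho_{\E v}$ before averaging.
\end{proof}

\subsection{The change of variables}

\begin{proof}[Proof of Lemma \ref{Lem:jacobian}]
Put $\Delta_x:=\langle g,S_x-1\rangle$. By \eqref{dirichlet} we have
$\|g\|=O_P(N^{-1/2})$ and $\E\Delta_x^2\le\sigma^2/(\alpha N^2)$. Therefore
\begin{equation}\label{Delta}
\max_x|\Delta_x|\le\sigma\|g\|=o_P(1),\qquad
N\sum_x\xi(x)\Delta_x^2=o_P(1).
\end{equation}
Consider the remainder
\[
\chi:=\theta-1-w=-\sum_x\xi(x)\frac{\Delta_x}{1+\Delta_x}S_x .
\]
Since $\|S_x\|\le\sqrt N+\sigma$, \eqref{Delta} and the Cauchy--Schwarz inequality
give $\|\chi\|=o_P(1)$. This is (a). Since
$\sum_x\xi(x)\Delta_x=\langle w,g\rangle$, we also obtain
\begin{equation}\label{sumchi}
\sum_y\chi(y)=-N\langle w,g\rangle+o_P(1).
\end{equation}
We now assume that $w$ is admissible and prove (b) in three steps.

\medskip\noindent{\bf Step 1: the density.}
For large $N$ we have $1+w>0$, so $\Psi$ maps the interior of $\Omega_N$ smoothly
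into itself. Parametrize this interior by $g=e^\ell/\sum_ye^{\ell(y)}$, with
$\ell$ in the quotient of $\R^\Lambda$ by the constants. In these coordinates
$\pi_N$ has density proportional to $\prod_yg(y)^\alpha$. Let
\[
\Phi(\ell):=\sum_x\xi(x)\log\langle S_x,e^\ell\rangle,\qquad
k_x:=\frac{gS_x}{\langle g,S_x\rangle}.
\]
The function $\Phi$ is convex on $\R^\Lambda$. Its gradient is
$\eta:=\Psi(g)=\sum_x\xi(x)k_x$, and its Hessian is $\diag(\eta)(I-Q)$, where
\[
Q(y,z):=\frac1{\eta(y)}\sum_x\xi(x)k_x(y)k_x(z).
\]
Thus the differential of $\ell\mapsto\log\eta$ is $I-Q$.

The matrix $Q$ is stochastic and similar to a positive semidefinite matrix. Write
its eigenvalues as $1,q_1,\dots,q_{N-1}\in[0,1]$, the first corresponding to the
constants, and let
\[
\tau:=\operatorname{tr}Q-1=\sum_jq_j .
\]
The Jacobian on the quotient is $J=\prod_j(1-q_j)\in[1-\tau,1]$.

The map $\Psi$ is injective on $\{\tau<1\}$. Indeed, if
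$\nabla\Phi(\ell)=\nabla\Phi(\ell')$, then $\Phi$ is affine between $\ell$ and
$\ell'$. So $\ell'-\ell$ lies in the kernel of the Hessian at $\ell$, and this
kernel consists of the constants when $\tau<1$.

Consequently, for a Borel set $A\subset\{\tau<1\}$, the image under $\Psi$ of the
restriction of $\pi_N$ to $A$ has a density with respect to $\pi_N$. At the point
$\Psi(g)$, $g\in A$, this density equals
\begin{equation}\label{density}
\mathcal D(g):=J^{-1}\prod_y\theta(y)^{-\alpha}.
\end{equation}

\medskip\noindent{\bf Step 2: asymptotics.}
By (a), $\|\theta-1\|_\infty=o_P(1)$. We have
$k_x-g=g\,(S_x-1-\Delta_x)/(1+\Delta_x)$. Bounding a variance by a second moment,
first in $x$ and then in $y$, we get
\begin{align*}
\tau=\sum_{x,y}\xi(x)\frac{(k_x(y)-\eta(y))^2}{\eta(y)}
&\le\sum_{x,y}\xi(x)\frac{(k_x(y)-g(y))^2}{\eta(y)}\\
&\le\frac1{\min\theta}\sum_x\xi(x)
\frac{\langle g,(S_x-1)^2\rangle}{(1+\Delta_x)^2}.
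\end{align*}
Since $\E\langle g,(S_x-1)^2\rangle\le\sigma^2/N\to0$, it follows that
$\tau=o_P(1)$ and $J=1+o_P(1)$. Expanding $\log\theta$ to second order in
\eqref{density} and using \eqref{sumchi},
\begin{equation}\label{logD}
\log\mathcal D(g)=\alpha N\langle w,g\rangle+\frac\alpha2\|w\|^2+o_P(1).
\end{equation}
On the other hand,
\[
N\langle w,\Psi(g)\rangle
=N\langle w,g\rangle+N\langle w^2,g\rangle+\langle Nwg,\chi\rangle .
\]
By \eqref{dirichlet}, the second term has mean $\|w\|^2$ and variance at most
$\|w\|_\infty^2\|w\|^2/\alpha\to0$. Also $\|Nwg\|=O_P(1)$, so the third term is
$o_P(1)$. Comparing with \eqref{logD},
\[
\log\mathcal D(g)=\log\rho_w(\Psi(g))+o_P(1).
\]

\medskip\noindent{\bf Step 3: conclusion.}
By Step 2 there are $\eps'_N\to0$ and sets $A\subset\{\tau<1\}$ with
$\pi_N(A)\to1$, on which $\mathcal D\le e^{\eps'_N}\rho_w\circ\Psi$. Let $\nu$ be
$e^{-\eps'_N}$ times the image of the restriction of $\pi_N$ to $A$. Then $\nu$
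has mass $1-o(1)$ and is dominated by both $\mathrm{Law}(\Psi(g))$ and
$\rho_w\pi_N$. These two measures have mass $1+o(1)$, and (b) follows.
\end{proof}

\subsection{Removing the small denominators}

\begin{proof}[Proof of Lemma \ref{Lem:bias}]
Let $\zeta$ be an independent Gamma variable of shape $2$ and rate $\alpha$.
Biasing the law of $\gamma_0$ by $\gamma_0(x)^2$ amounts to replacing $\gamma_0$
by $\gamma_0+\zeta\e_x$. This operation leaves $K_t$ and $v_x$ unchanged. It turns
$\gamma_t$ into $\gamma_t+\zeta K_t(x,\cdot)$, and hence $R_x$ into
\[
R^*_x:=\frac{R_x}{1+\zeta R_x/N}.
\]
The expectation in \eqref{H2} equals
$\E[\gamma_0(x)^2\|\Pi R_x-v_x\|^2]$. So \eqref{H2} says that
\begin{equation}\label{star}
\eps^*_N:=\max_x\E\|\Pi R^*_x-v_x\|^2\to0 .
\end{equation}
We take
\[
G:=\Big\{\Sigma\ge N/2,\ \max_{x,y}R_x(y)\le\sqrt N\Big\}.
\]

Suppose that $\Sigma\ge N/2$, $\zeta\le1$ and $\max_yR_x(y)>\sqrt N$. Then
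$\max_yR^*_x(y)\ge\sqrt N/2$, while \eqref{normal} gives
$\min_yR_x^*(y)\le N/\Sigma\le2$. Hence $\|\Pi R^*_x\|\ge\sqrt N/4-1$, and by
\eqref{H1} we get $\|\Pi R^*_x-v_x\|\ge\sqrt N/5$ for large $N$. By \eqref{star}
this has probability at most $25\eps^*_N/N$. Since $\zeta$ is independent, a union
bound over $x$ gives
\[
\P(G^c)\le\P(\Sigma<N/2)+\frac{25\,\eps^*_N}{\P(\zeta\le1)}\to0 .
\]

If $\zeta\le1$, the function $r\mapsto r-r/(1+\zeta r/N)$ is
$2N^{-1/2}$-Lipschitz on $[0,\sqrt N]$. Since
$\|\Pi f\|^2=\frac1{2N}\sum_{y,z}(f(y)-f(z))^2$, on $G\cap\{\zeta\le1\}$ we have
\[
\|\Pi R_x-\Pi R^*_x\|\le\frac{2}{\sqrt N}\|\Pi R_x\|
\le\frac2{\sqrt N}\|\Pi R_x-v_x\|+2\eps_N .
\]
On this event, and for $N\ge16$, it follows that
\[
\|\Pi R_x-v_x\|\le2\|\Pi R^*_x-v_x\|+4\eps_N .
\]
The first claim follows from \eqref{star} and the independence of $\zeta$.

Summing the first claim over $x$ and using \eqref{H1}, we obtain
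$\max_x\|\Pi R_x\|=o_P(\sqrt N)$. Since $\|\gamma_t\|=O_P(\sqrt N)$,
\eqref{normal} gives $\max_x|\bar R_x-1|=o_P(1)$. The second claim follows.
\end{proof}

\section{Total variation distance on the segment}\label{sec:segment}

In this section the graph is the segment. The explicit spectrum gives
\[
\lambda\asymp N^{-2},\qquad
\lambda_j\ge\frac{2j^2}{N^2}\ge\frac{4j^2}{\pi^2}\lambda,\qquad
\phi_j^2\le\frac2N,\qquad
(\nabla_e\phi_j)^2\le\frac{4\lambda_j}N .
\]
It follows that
\begin{equation}\label{psi1}
\psi(u)\le u^{-1/2},\qquad
\int_0^\infty e^{\kappa\lambda u}\psi(u)\dd u\le\frac2N\sum_j\frac1{\lambda_j}\le CN,
\end{equation}
and that for $u\ge1/\lambda$,
\begin{equation}\label{psi2}
\psi(u)\le\frac CNe^{-2\lambda u},\qquad
\|p_u(\e_k-\e_{k+1})\|^2\le\frac{C\lambda}Ne^{-2\lambda u}.
\end{equation}
Here is the second moment estimate that we need.

\begin{proposition}\label{Prop:segment}
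For all $x\in\Lambda$ and $t\ge4/\lambda$,
\[
N^2\,\E\big\|\Pi h^x_t-\gamma_0(x)\Pi p_t\e_x\big\|^2\le Ce^{-\kappa\lambda t}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Th:main}]
Let $\xi=\xi_N$ be any sequence and $t=t_N$. Passing to a subsequence, we may
assume that $\|u^\xi_t\|$ is bounded or tends to infinity.

In the first case, take $v_x=N\Pi p_t\e_x$, so that $v=u^\xi_t$. We have
$\|v_x\|^2\le CNe^{-2\lambda t}$ and
$\|v\|_\infty\le2\sum_je^{-\lambda_jt}\to0$, which gives \eqref{H1}. Proposition
\ref{Prop:segment} gives \eqref{H2}. By Proposition \ref{Prop:criterion}(b),
\begin{equation}\label{local}
\big\|P^\xi_t-\rho_{u^\xi_t}\,\pi_N\big\|_{TV}\to0,
\end{equation}
and the distance to $\pi_N$ is $F(\|u^\xi_t\|)+o(1)$.

In the second case, fix $r>0$ and choose $t'\ge t$ with $\|u^\xi_{t'}\|=r$. The
distance is non-increasing in time, so by the first case it is at least
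$F(r)-o(1)$ at time $t$. Letting $r\to\infty$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:profile}]
Set $\cA(\xi):=\sum_k\xi(k)\cos(\pi(k-\frac12)/N)$. At
$t=(\frac12\log N+s)/\lambda$, the modes $j\ge2$ in \eqref{heat} are negligible.
Thus, in Euclidean norm and uniformly in $\xi$,
\begin{equation}\label{firstmode}
u^\xi_t=\sqrt2\,e^{-s}\cA(\xi)\,\phi_1+o(1).
\end{equation}
Since $\max_\xi|\cA(\xi)|=\cos(\pi/2N)$, Theorem \ref{Th:main} gives the profile.
The expansion of $T_N(\eps)$ follows from $1/\lambda=2N^2/\pi^2+O(1)$.
\end{proof}

To prove Proposition \ref{Prop:segment}, we first estimate $V$ and $D$.

\begin{lemma}\label{Lem:nash}
Uniformly in $x$, we have $V(s)\le Cs^{-1/2}$ for $s>0$, and
\[
V(s)\le\frac CNe^{-2\kappa\lambda s}\quad(s\ge1/\lambda),\qquad
D(s)\le\frac{C\lambda}Ne^{-\kappa\lambda s}\quad(s\ge3/\lambda).
\]
\end{lemma}

\begin{proof}
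Since $h_s\ge0$, we have $\|\Pi p_uh_s\|^2\le m_s^2\psi(u)$. Together with
$1-e^{-2\lambda_ju}\le2\lambda_ju$ and \eqref{psi1}, this gives
\[
V\le Cu^{-1/2}+uD\qquad\text{for every }u>0 .
\]
Optimizing in $u$ yields $D\ge V^3/C$. The two bounds on $V$ now follow from
Lemma \ref{Lem:moments}(b).

For $D$, consider the Markov semigroup $\cQ_s=\E[H_s\otimes H_s]$ on $\Lambda^2$.
The matrices $K_s$ and $H_s$ have the same law. Multiplying two copies of
\eqref{duality} and taking expectations shows that $\cQ_s$ is reversible with
respect to
\[
\mu(y,z):=\E[\gamma_0(y)\gamma_0(z)]=1+\alpha^{-1}\ind_{y=z}.
\]
Hence $\cB_s(f,f'):=-\partial_s\langle f,\cQ_sf'\rangle_\mu$ is a positive
semidefinite bilinear form, and $\cB_s(f,f)$ is non-increasing in $s$.

Let $f$ be the indicator of the diagonal and $f_x$ that of $(x,x)$. With
$\mu_0=1+\alpha^{-1}$,
\[
\langle f,\cQ_sf_x\rangle_\mu=\mu_0\,\E\|h^x_s\|^2,\qquad
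\langle f_x,\cQ_sf_x\rangle_\mu=\mu_0\,\E[h^x_s(x)^2].
\]
Writing $D_x,V_x$ to display the starting point, we thus have
$\cB_s(f,f_x)=\mu_0\kappa D_x(s)$.

Let $s\ge3/\lambda$. Since $f=\sum_{x'}f_{x'}$, averaging over
$[s-1/\lambda,s]$ and using $\kappa D\le-V'$ gives
\[
\cB_s(f,f)\le\mu_0\lambda\sum_{x'}V_{x'}(s-1/\lambda)
\le C\lambda e^{-2\kappa\lambda s}.
\]
Next, choose $u\in[1/\lambda,2/\lambda]$ such that
$D_x(u)\le\lambda V_x(1/\lambda)/\kappa\le C\lambda/N$. The inequality
$h_u(x)\le m_u/N+\sum_e|\nabla_eh_u|$ yields
\[
\E[h^x_u(x)^2]\le CN^{-2}+2ND_x(u)\le CN^{-2}.
\]
Averaging over $[u,u+1/\lambda]$,
\[
\cB_s(f_x,f_x)\le\lambda\langle f_x,\cQ_uf_x\rangle_\mu\le C\lambda N^{-2}.
\]
The Cauchy--Schwarz inequality for $\cB_s$ gives the bound on $D_x(s)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:segment}]
We apply Lemma \ref{Lem:moments}(c) to
\[
q_s(y)=\Pi p_{t-s}\e_y-\Pi p_t\e_x .
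\]
Then $Y_0=0$ and $Y_t=\Pi h_t-m_t\Pi p_t\e_x$, and
$\E\|Y_t\|^2\le\int_0^tD_{\omega_s}(s)\dd s$. We split this integral at
$3/\lambda$.

For $s\le3/\lambda$, the equation $(\partial_s+\cG)q_s=0$ and \eqref{psi2} give
\[
(\partial_s+\cG)\omega_s(y)=\frac12\sum_{z\sim y}\|q_s(z)-q_s(y)\|^2
\le\frac{C\lambda}Ne^{-2\lambda t}.
\]
We have $\langle\omega_0,h_0^2\rangle=\omega_0(x)=0$. Also
$\E\|h_s\|^2\le C(s^{-1/2}+N^{-1})$ by Lemma \ref{Lem:nash}. Integrating Lemma
\ref{Lem:moments}(a), we obtain
\[
\kappa\int_0^{3/\lambda}D_{\omega_s}(s)\dd s
\le\frac{C\lambda}Ne^{-2\lambda t}\int_0^{3/\lambda}\E\|h_s\|^2\dd s
\le C\lambda e^{-2\lambda t}.
\]

For $s\ge3/\lambda$ we use $\omega_s\le4\psi(t-s)$. By Lemma \ref{Lem:nash} and
\eqref{psi1},
\[
\int_{3/\lambda}^tD_{\omega_s}(s)\dd s
\le\frac{C\lambda}N\int_0^te^{-\kappa\lambda s}\psi(t-s)\dd s
\le C\lambda e^{-\kappa\lambda t}.
\]
Altogether $N^2\E\|Y_t\|^2\le Ce^{-\kappa\lambda t}$.

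It remains to replace $m_t$ by $\gamma_0(x)$. We have
$\gamma_0(x)-m_t=\langle\gamma_t-1,h_t\rangle$, and $\gamma_t$ is independent of
$h_t$. So $\E(\gamma_0(x)-m_t)^2=\alpha^{-1}\E\|h_t\|^2\le C/N$. By \eqref{psi2},
the replacement contributes at most $N^2\psi(t)\,C/N\le Ce^{-2\lambda t}$.
\end{proof}

\begin{remark}\label{Rem:range}
Let $\xi_*\equiv1/N$, so that $u^{\xi_*}_t=0$ for all $t$. Set
\begin{equation}\label{defZ}
Z(\eta):=\sqrt\alpha\,N\langle\phi_1,\eta\rangle .
\end{equation}
Under $\pi_N$, this variable has second moment at most $1$ and converges in law to
$\cZ$. The function $\xi\mapsto\var Z(\xi K_t)$ is convex, $\xi_*$ is the
barycentre of $\pi_N$, and $\E Z(\xi K_t)=e^{-\lambda t}Z(\xi)$. Hence
\[
\E[Z(\xi_*K_t)^2]\le\int\var Z(\xi K_t)\,\pi_N(\mathrm d\xi)
=(1-e^{-2\lambda t})\,\pi_N(Z^2).
\]
Testing against $\min(Z^2,b)$ with $b$ a large constant shows that
$\|P^{\xi_*}_t-\pi_N\|_{TV}$ stays bounded away from $0$ when $t=cN^2$. Thus the
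assumption $t_N/N^2\to\infty$ in Theorem \ref{Th:main} cannot be weakened.
\end{remark}

\section{Total variation distance on weighted graphs}\label{sec:general}

In this section we assume \eqref{hyp} and rescale time so that $\lambda=1$. The
spectral formula for $\psi$ shows that it is log-convex and that
\begin{equation}\label{psibounds}
N^{-1}e^{-2t}\le\psi(t)\le e^{-2t},\qquad\psi(t+r)\le e^{-2r}\psi(t).
\end{equation}
We consider times $t\in[\frac14\log N,2\log N]$. For those, $\psi(t)\ge e^{-6t}$,
and log-convexity gives
\begin{equation}\label{slow}
\psi(t-r)\le\psi(t)^{1-r/t}\le e^{6r}\psi(t),\qquad0\le r\le t .
\end{equation}
Define
\[
L:=-\tfrac12\log(\beta_N\log N)\to\infty,\qquad\delta:=L^{-1/2},\qquad
v_x:=N\Pi p_{t-\delta}K_\delta(x,\cdot).
\]
Since $K_\delta(x,\cdot)$ is a probability vector with mean $p_\delta\e_x$, we
have $\E v_x=N\Pi p_t\e_x$. By \eqref{slow},
\begin{equation}\label{vx}
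\|v_x\|^2\le e^{6\delta}N^2\psi(t),\qquad
\E\|v_x-\E v_x\|^2\le N^2\big(e^{6\delta}\psi(t)-\|\Pi p_t\e_x\|^2\big).
\end{equation}

\begin{proposition}\label{Prop:general}
Uniformly in $x\in\Lambda$ and $t\in[\frac14\log N,2\log N]$,
\[
\E\big\|N\Pi h^x_t-\gamma_0(x)v_x\big\|^2=o\big(N^2\psi(t)\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Th:graphs}]
Both $d_N$ and $\psi$ are non-increasing, and $N^2\psi$ goes continuously from
$N^2-N$ to $0$. So it suffices to show that $d_N(t)\to F(r)$ when
$N\sqrt{\psi(t)}=r$, for each fixed $r>0$. By \eqref{psibounds}, such a time lies
in $[\frac14\log N,2\log N]$ for large $N$.

By \eqref{vx}, $\|v_x\|\le e^{3\delta}r$. Splitting off a factor $p_{1/2}$ and
using \eqref{slow},
\[
\|v_x\|_\infty\le\sqrt{\psi(1/2)}\;N\sqrt{\psi(t-\delta-1/2)}
\le Cr\sqrt{\beta_N}\to0 .
\]
Thus \eqref{H1} holds for every $\xi$, and \eqref{H2} is given by Proposition
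\ref{Prop:general}. Proposition \ref{Prop:criterion}(a) yields
$d_N(t)\le F(r)+o(1)$.

For the lower bound, take $\xi=\e_x$ with $\|\Pi p_t\e_x\|^2=\psi(t)$. By
\eqref{vx}, Proposition \ref{Prop:criterion}(b) applies and gives the distance
$F(r)+o(1)$. The statements about $t_*$ follow from \eqref{psibounds}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:general}]
Let $\Pi_L$ be the projection on the span of the $\phi_j$ with $j\ge1$ and
$\lambda_j\le L$. Put
\[
\psi_L(u):=\max_y\|\Pi_Lp_u\e_y\|^2,\qquad V_L(u):=\E\|\Pi_Lh_u\|^2 .
\]
The remaining modes are controlled by
\begin{equation}\label{high}
V-V_L\le D/(2L).
\end{equation}

\medskip\noindent{\bf Step 1: the low modes of the heat kernel.}
Let $a:=e^L\beta_N$. Then $at\le2(\beta_N\log N)^{1/2}\to0$ and
$\psi_L(0)\le a$. Define $b$ by $ae^{-bt}=\psi(t)$. Since
$e^{-6t}\le\psi(t)\le\psi(1/2)\le a\le1$, we have $b\in[0,6]$. As $\psi_L$ is
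log-convex and $\psi_L(t)\le\psi(t)$,
\[
\psi_L(u)\le ae^{-bu},\qquad0\le u\le t .
\]
Set $I_r:=\int_r^te^{bs}D(s)\dd s$. Lemma \ref{Lem:moments}(c) with
$q_s(y)=\Pi_Lp_{u-s}\e_y$ gives, for $0\le r\le u\le t$,
\begin{equation}\label{low}
\E\|\Pi_L(h_u-p_{u-r}h_r)\|^2\le\int_r^uD(s)\psi_L(u-s)\dd s\le ae^{-bu}I_r .
\end{equation}
In particular, taking $r=0$, we have $V_L(u)\le ae^{-bu}(1+I_0)$.

\medskip\noindent{\bf Step 2: little energy is dissipated after time $\delta$.}
We use $\kappa D\le-V'$, integrate by parts, and apply \eqref{high}:
\begin{equation}\label{loop}
\kappa I_r\le e^{br}V(r)+b\int_r^te^{bs}V(s)\dd s
\le e^{br}V(r)+6at(1+I_0)+\frac3LI_r .
\end{equation}
Taking $r=0$ shows that $I_0\le2/\kappa$ for large $N$. Hence
$V_L(u)\le Cae^{-bu}$. By \eqref{high} we also have $V'\le-2\kappa L(V-V_L)$, and
therefore
\[
V(u)\le e^{-2\kappa Lu}+Cae^{-bu},\qquad0\le u\le t .
\]
Since $L\delta\to\infty$ and $\psi(t)\ge e^{-6t}$, this bound and \eqref{loop}
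give
\begin{equation}\label{three}
V(\delta)\to0,\qquad I_\delta\to0,\qquad V(t-1)\le C\psi(t).
\end{equation}

\medskip\noindent{\bf Step 3: the noise produced after time $\delta$.}
For $u\ge\delta$, let $W(u):=\E\|\Pi p_{u-\delta}h_\delta\|^2$. By the martingale
property,
\[
\cN(u):=\E\|\Pi(h_u-p_{u-\delta}h_\delta)\|^2=V(u)-W(u).
\]
Choose $u\in[t-\delta,t]$ such that $D(u)\le V(t-1)/(\kappa\delta)$; this is
possible because $\kappa D\le-V'$. The function $W$ is convex and $0\le W\le V$,
so $W(u)-W(t)\le\delta V(t-1)$. Since $V$ is non-increasing,
\[
\cN(t)\le\cN(u)+\delta V(t-1).
\]
The low modes in $\cN(u)$ are bounded by \eqref{low}. The other modes contribute
at most $V(u)-V_L(u)\le D(u)/(2L)$. By \eqref{three},
\[
\cN(t)\le C\psi(t)\Big(I_\delta+\frac1{L\delta}+\delta\Big)=o(\psi(t)).
\]

\medskip\noindent{\bf Step 4: conclusion.}
By \eqref{duality}, $\gamma_0(x)v_x=N\Pi p_{t-\delta}(\gamma_\delta h_\delta)$. The
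coordinates of $\gamma_\delta$ are i.i.d.\ and independent of $h_\delta$, so
\[
\E\big\|\Pi p_{t-\delta}\big((\gamma_\delta-1)h_\delta\big)\big\|^2
\le\alpha^{-1}\psi(t-\delta)\,\E\|h_\delta\|^2
\le C\psi(t)\big(V(\delta)+N^{-1}\big).
\]
This is $o(\psi(t))$ by \eqref{three}, and together with Step 3 it proves the
proposition.
\end{proof}

We end with the sufficient condition announced in Section \ref{sec:graphs}. The
bound is of a standard type, and here time is not rescaled.

\begin{lemma}\label{Lem:return}
If $c_e\ge1$ for every edge, then $p_t(x,x)\le N^{-1}+3t^{-1/2}$ for all $x$ and
$t>0$. In particular, \eqref{hyp} holds as soon as $\lambda(\log N)^2\to0$.
\end{lemma}

\begin{proof}
Let $f=p_t\e_x$ and $b=f(x)-1/N>0$. The set $\{f>1/N+b/2\}$ is not all of
$\Lambda$ and has at most $2/b$ points. So some path of at most $2/b$ edges leads
from $x$ out of this set, and $f$ drops by at least $b/2$ along it. Hence
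\[
\frac{b^3}8\le\sum_ec_e(\nabla_ef)^2=2\sum_j\lambda_je^{-2\lambda_jt}\phi_j(x)^2
\le\frac{2b}{et}.\qedhere
\]
\end{proof}

\section{Separation distance}

We return to the segment and prove Theorem \ref{Th:sep}.

\subsection{Equality of the two distances}
Clearly $d^{\,\sep}_N\le d'_N$. Conversely, let $B$ be closed. By Fatou's lemma,
the map $\xi\mapsto P^\xi_t(B)=\P(\xi K_t\in B)$ is upper semicontinuous. Taking
for $A$ a small neighbourhood of $\xi$, which has positive measure, we obtain
\[
P^\xi_t(B)\ge\big(1-d^{\,\sep}_N(t)\big)\pi_N(B).
\]
By inner regularity this extends to all Borel sets $B$. Thus
$d'_N\le d^{\,\sep}_N$.

From now on, $t=(\log N+s)/\lambda$ with $s$ fixed.

\subsection{Upper bound}
Let $f^\xi$ be the density of the absolutely continuous part of $P^\xi_{t/2}$ with
respect to $\pi_N$. By the semigroup property and reversibility,
\begin{align*}
P^\xi_t(B)\ge\int f^\xi(\eta)P^\eta_{t/2}(B)\,\pi_N(\mathrm d\eta)
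&=\int_BP^{\xi'}_{t/2}(f^\xi)\,\pi_N(\mathrm d\xi')\\
&\ge\pi_N(B)\inf_{\xi'}\pi_N(f^\xi f^{\xi'}).
\end{align*}
Recall $Z$ from \eqref{defZ}. By \eqref{local}, \eqref{firstmode} and Lemma
\ref{Lem:tilt}(c), for any sequence $\xi$,
\[
\pi_N\big(|f^\xi-e^{b_\xi Z-b_\xi^2/2}|\big)\to0,\qquad
b_\xi:=\sqrt{2\alpha}\,e^{-s/2}\cA(\xi).
\]
Take any two sequences $\xi,\xi'$, and a subsequence along which $b_\xi\to b$ and
$b_{\xi'}\to b'$. Then $f^\xi f^{\xi'}$ converges in law to
$\exp((b+b')\cZ-(b^2+b'^2)/2)$, which has mean $e^{bb'}$. Since $|\cA|\le1$, we
have $bb'\ge-2\alpha e^{-s}$. Fatou's lemma gives
\[
\liminf_{N\to\infty}\big(1-d'_N(t)\big)\ge\exp(-2\alpha e^{-s}).
\]

\subsection{Lower bound}
Take $\xi=\e_1$ and write $S=S_1$. By \eqref{repr}, $\eta_t$ is proportional to
$\gamma_tS$. The vector $S$ is non-increasing, since $\e_1$ is non-increasing and
each $M(e,u)$ preserves this property. Consider the sets
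\[
B_\eps:=\Big\{\eta\in\Omega_N:\ \sum_{k<N}\eta(k)\le\eps\,\eta(N)\Big\}.
\]
If $S(N)=0$, then $\eta_t\notin B_\eps$. Otherwise put $r_k=S(k)/S(N)\ge1$. Then
\[
\frac{\P(\eta_t\in B_\eps\mid S)}{\pi_N(B_\eps)}
=\frac{\P\big(\sum_{k<N}r_k\gamma_t(k)\le\eps\gamma_t(N)\mid S\big)}
{\P\big(\sum_{k<N}\gamma_t(k)\le\eps\gamma_t(N)\big)}\le1 .
\]
Change variables to $r_k\gamma_t(k)/\eps$ in the numerator and to
$\gamma_t(k)/\eps$ in the denominator, for $k<N$. This shows that the ratio tends
to $\prod_{k<N}r_k^{-\alpha}$ as $\eps\to0$. By dominated convergence,
\begin{equation}\label{corner}
1-d'_N(t)\le\E\Big[\ind_{S(N)>0}
\exp\Big(-\alpha\sum_k\log\frac{S(k)}{S(N)}\Big)\Big].
\end{equation}

It remains to estimate $S$. The segment satisfies \eqref{hyp} by Lemma
\ref{Lem:return}, and $\lambda t\in[\frac14\log N,2\log N]$ for large $N$. By
\eqref{heat}, we have $\|\Pi p_t\e_1\|^2\sim\psi(t)$ and $N^2\psi(t)\asymp1/N$.
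We apply Proposition \ref{Prop:general} and \eqref{vx} with $x=1$. Since
$\gamma_0(1)$ is positive with a law that does not depend on $N$, we obtain
\[
\Pi R_1=N\Pi p_t\e_1+o_P(N^{-1/2}).
\]
Then \eqref{normal} gives $\bar R_1=1+o_P(1)$. Using \eqref{heat} once more,
\[
S(k)=1+\frac{2e^{-s}}N\cos\frac{\pi(k-\frac12)}N+\chi(k),\qquad
\|\chi\|=o_P(N^{-1/2}).
\]
In particular $S(1)=1+o_P(1)$.

Fix a small $\eps>0$. By monotonicity, $S(N)$ is at most the average of $S$ over
the last $\lfloor\eps N\rfloor$ sites. By the Cauchy--Schwarz inequality, the
average of $\chi$ over these sites is $o_P(1/N)$. Hence
\[
N(1-S(N))\ge2e^{-s}\cos(\pi\eps)-o_P(1).
\]
When $S(N)>0$, the bound $S\le S(1)$ and the identity $\bar S=1$ give
\[
\sum_k\log\frac{S(k)}{S(N)}\ge\sum_k\frac{S(k)-S(N)}{S(1)}
=\frac{N(1-S(N))}{S(1)}.
\]
The variable inside the expectation in \eqref{corner} is at most $1$. Letting
$N\to\infty$ and then $\eps\to0$, we conclude that
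\[
\limsup_{N\to\infty}\big(1-d'_N(t)\big)\le\exp(-2\alpha e^{-s}).
\]
This completes the proof of Theorem \ref{Th:sep}.\qed

\end{document}
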